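\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\WF}{\operatorname{WF}}

\begin{document}

\title{Exponents and Nilpotent Orbits over Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an irreducible admissible representation of a reductive group over a local field of characteristic zero, we bound the Langlands exponent from below in terms of the centralizer of any maximal orbit in the wave front set. In particular, these orbits are distinguished for every tempered representation of every reductive $p$-adic group. The bound is optimal for each nilpotent orbit of $\mathrm{GL}_n$.
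\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a local field of characteristic zero, let $G$ be the group of $F$-points of a connected reductive group, and let $\pi$ be an irreducible admissible representation of $G$. We regard complex groups as real groups, so $F$ is $\R$ or $p$-adic. We identify the Lie algebra $\g$ with $\g^*$ by an invariant form $\kappa$ extending the Killing form of $[\g,\g]$, and we write $\g^X$ for the centralizer of $X$ in $\g$. For $F=\R$, let $\WF(\pi)$ be the set of nilpotent orbits in the wave front cycle of $\pi$ \cite{BV}, \cite{SV}. For $F$ $p$-adic, let $\WF(\pi)$ be the set of nilpotent $G$-orbits that are maximal, for closure in the $p$-adic topology, among those occurring in the local character expansion of $\pi$.

For a split torus $A$, put $\fa=X_*(A)\otimes\R$. If $E=\bigoplus_\alpha E_\alpha$ is an algebraic representation of $A$ and $D\in\fa$, put
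$$\rho_E(D)=\frac12\sum_{\alpha(D)>0}(\dim E_\alpha)\,\alpha(D).$$
Fix a maximal split torus $A_0\subset G$ with Weyl group $W$. In the Langlands classification, $\pi$ is a quotient of a representation induced from $\sigma\otimes|\cdot|^{\nu_\pi}$, with $\sigma$ tempered and $\nu_\pi\in\fa_0^*$. The orbit $W\nu_\pi$ is determined by $\pi$, and $\nu_\pi=0$ exactly when $\pi$ is tempered.

\begin{theorem}\label{main}
Let $\cO\in\WF(\pi)$, let $X\in\cO$, and let $A$ be a maximal split torus in a Levi factor $L$ of $Z_G(X)$. Conjugate these data so that $A\subset A_0$. Then there is a linear form $\chi\in\fa^*$ such that
$$\chi(D)+\rho_{\g^X}(D)\ \le\ \max_{w\in W}\,\langle w\nu_\pi,D\rangle\qquad\text{for all }D\in\fa.$$
If $\pi$ is unitary, or merely Hermitian, one may take $\chi=0$.
\end{theorem}

Thus a noncompact reductive centralizer keeps $\pi$ an explicit distance away from the tempered dual. The case $\nu_\pi=0$ reads as follows.

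\begin{corollary}\label{tempered}
If $\pi$ is tempered, then $L/Z(G)$ is compact. In other words, every orbit in $\WF(\pi)$ is distinguished: it meets no Levi subalgebra of a proper parabolic subalgebra defined over $F$.
\end{corollary}

For $F=\R$, this corollary is the main theorem of Harris \cite{H}, which settled a conjecture of Vogan. For $p$-adic $F$, it was proved by M\oe glin \cite{M} when $G$ is classical. For general $p$-adic $G$ it was known for supercuspidal representations \cite{MW}, \cite{M}, and Gomez, Gourevitch and Sahi \cite{GGS2} extended that case to quasi-cuspidal representations and covering groups. Analogues for the arithmetic wave front sets of classical groups appear in \cite{JLZ} and \cite{JLLMZ}. To our knowledge, the corollary is new for general $p$-adic groups, and the inequality of Theorem \ref{main} is new over $\R$ as well.

There is also a version in terms of integrability. Its shape recalls the temperedness criterion of Benoist and Kobayashi \cite{BK}, from whom we borrow the functions $\rho_E$.

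\begin{corollary}\label{Lq}
Let $2\le q<\infty$. Suppose that $\pi$ has unitary central character and that its smooth (for $F=\R$, $K$-finite) matrix coefficients lie in $L^{q+\epsilon}(G/Z(G))$ for all $\epsilon>0$. Then, with $X$ and $A$ as in Theorem \ref{main},
$$2\rho_{\g}(D)\le q\,\rho_{\g/\g^X}(D)\qquad\text{for all }D\in\fa.$$
\end{corollary}

Here and below $K$ is a maximal compact subgroup. In section five we show that Theorem \ref{main} and Corollary \ref{Lq} are optimal for every nilpotent orbit of $\mathrm{GL}_n$, and that Corollary \ref{Lq} gives the exact integrability exponents of the minimal representations of $E_6$, $E_7$ and $E_8$. For earlier work on decay of matrix coefficients in these cases, see \cite{DGM} and \cite{LZ}.

These results come from a statement about Jacquet modules. Call $D\in\fa$ \emph{regular} if no nonzero weight of $A$ on $\g$ vanishes at $D$. A regular $D$ defines a parabolic subgroup $P_D=MN$, with $M=Z_G(A)$ and $\fn=\bigoplus_{\alpha(D)>0}\g_\alpha$. For a representation $E$ of $A$ over $F$, write $\delta_E(a)=|\det(a|_E)|$. The normalized Jacquet module is $\pi_N\otimes\delta_\fn^{-1/2}$ if $F$ is $p$-adic. If $F=\R$ it is $(V/\fn V)\otimes\delta_\fn^{-1/2}$, where $V$ is the Harish-Chandra module of $\pi$. An \emph{exponent} of $\pi$ along $P_D$ is the real part $\mu\in\fa^*$ of a generalized weight of $A$ (of $\fa$, if $F=\R$) on this module.

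\begin{theorem}\label{exponents}
Let $X$ and $A$ be as in Theorem \ref{main}. There is a single $\chi\in\fa^*$ such that, for every regular $D\in\fa$, some exponent $\mu$ of $\pi$ along $P_D$ satisfies
$$\mu(D)\le\chi(D)-\rho_{\g^X}(D).$$
\end{theorem}

What matters is that the same $\chi$ serves for a parabolic subgroup and its opposite. The term $\rho_{\g^X}$ has a simple source: quantizing the tangent space $\g/\g^X$ of the orbit shifts weights by $\rho_{\g/\g^X}$, while the Jacquet module is normalized by $\rho_\g$. Section two makes this precise for $p$-adic groups, by following the action of $A$ through the deformation of Whittaker models in \cite{GGS1}. Over $\R$ the corresponding facts about Whittaker models are not known in general. In section three we use instead Losev's method of completing a module at a point of its associated variety \cite{L1}, \cite{L2}, \cite{L3}. Neither argument uses the results of \cite{H} or \cite{M}.

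All four statements extend to finite central extensions of $G$, provided that for nonlinear real groups $\WF(\pi)$ is defined through the associated variety; see the end of section four. We do not determine which distinguished orbits occur for tempered representations. As noted in \cite{H}, complex groups show that some do not.

\section{Root Exchange and a Theorem of M\oe glin and Waldspurger}

For the rest of the paper, fix an $\mathfrak{sl}_2$-triple $\{X,H,Y\}$, with $[H,X]=2X$, whose centralizer is $L$. If $X=0$, the triple is zero. In this section $F$ is $p$-adic. Put
$$\varphi(u)=\kappa(X,u),\qquad \omega(u,v)=\varphi([u,v]).$$
The form $\omega$ is $A$-invariant and has radical $\g^X$. Fix a nontrivial character $\psi$ of $F$, compatible with the Fourier transform in the local character expansion. Another choice only rescales $X$, which does not affect our statements.

Suppose $S\in\g$, the operator $\operatorname{ad}S$ is diagonalizable with rational eigenvalues, and $[S,X]=-2X$. Write $\g^S_r$ for the eigenspaces, and $\g^S_{\ge1}$, $\g^S_{>1}$ for the evident sums. The form $\omega$ pairs $\g^S_r$ only with $\g^S_{2-r}$. If $\fr$ is an isotropic subspace with $\g^S_{>1}\subset\fr\subset\g^S_{\ge1}$, then $\fr$ is a nilpotent subalgebra and $\exp u\mapsto\psi(\varphi(u))$ is a character of $\exp\fr$. Let $\pi_\fr$ be the largest quotient of $\pi$ on which $\exp\fr$ acts by this character.

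\begin{theorem}[M\oe glin and Waldspurger]\label{MW}
Suppose $G\cdot X\in\WF(\pi)$. If $\fr$ is a maximal isotropic subspace of $\g^S_{\ge1}$, then $c=\dim\pi_\fr$ is finite, nonzero, and independent of $S$ and $\fr$.
\end{theorem}

This is proved in \cite{MW}, and in \cite{Va} for residue characteristic two. For the formulation with rational $S$, see \cite[Theorem 4.3.1]{GGS1} and \cite[\S1.1]{GGS2}.

When $A$ centralizes $S$ and normalizes $\fr$, it acts on $\pi_\fr$, and we define
$$J(\fr)=\pi_\fr\otimes\delta_\fr^{-1/2}.$$
The next statement is the root exchange lemma of \cite{GRS}, with the action of $A$ recorded.

\begin{lemma}\label{exchange}
Suppose $A$ centralizes $S$. Let $\fr_1,\fr_2$ be $A$-stable isotropic subspaces between $\g^S_{>1}$ and $\g^S_{\ge1}$, and put $\mathfrak c=\fr_1\cap\fr_2$. If $\omega$ pairs $\fr_1/\mathfrak c$ perfectly with $\fr_2/\mathfrak c$, then $J(\fr_1)\cong J(\fr_2)$ as representations of $A$.
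\end{lemma}

\begin{proof}
Put $\mathfrak x=\fr_1/\mathfrak c$ and $\mathfrak y=\fr_2/\mathfrak c$. For $u\in\fr_1+\fr_2$, the operator $\tau(u)=\psi(-\varphi(u))\pi(\exp u)$ acts on $\pi_{\mathfrak c}$ and depends only on $u$ modulo $\mathfrak c$. The Campbell--Hausdorff formula gives
$$\tau(u)\tau(v)=\psi(\tfrac12\omega(u,v))\,\tau(u+v).$$
So $\pi_{\mathfrak c}$ is a smooth representation of the Heisenberg group of $\mathfrak x\oplus\mathfrak y$ with central character $\psi$. Its $\mathfrak x$-coinvariants are $\pi_{\fr_1}$, and its $\mathfrak y$-coinvariants are $\pi_{\fr_2}$. By the smooth Stone--von Neumann theorem \cite[Chapter 2]{MVW}, it is a direct sum of copies of the Schr\"odinger representation on $C_c^\infty(\mathfrak y)$. Hence the map
$$\pi_{\mathfrak c}\to C_c^\infty(\mathfrak y,\pi_{\fr_1}),\qquad v\mapsto f_v,\quad f_v(y)=[\tau(y)v],$$
is an isomorphism, and $I(v)=\int_{\mathfrak y}f_v(y)\,dy$ induces a linear isomorphism $\pi_{\fr_2}\to\pi_{\fr_1}$.

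For $a\in A$ we have $f_{av}(y)=af_v(a^{-1}y)$, so $I(av)=\delta_{\mathfrak y}(a)\,aI(v)$. Since $\mathfrak x$ is dual to $\mathfrak y$, we also have $\delta_{\fr_2}/\delta_{\fr_1}=\delta_{\mathfrak y}/\delta_{\mathfrak x}=\delta_{\mathfrak y}^2$. Thus $I$ is an equivariant map $J(\fr_2)\to J(\fr_1)$.
\end{proof}

Put $h=-H$, and let $\g(i,\alpha)$ be the subspace where $h$ has eigenvalue $i$ and $A$ has weight $\alpha$. Then $\omega$ pairs $\g(i,\alpha)$ only with $\g(2-i,-\alpha)$, and $\g^X$ lies in the degrees $i\le0$. In particular, $\omega$ is symplectic on $\g^h_1$ and on $\g(1,0)$. Fix a Lagrangian $\ell\subset\g(1,0)$, and put
$$\fr_M=\ell\oplus\bigoplus_{i\ge2}\g(i,0)\ \subset\ \operatorname{Lie}(M).$$
For regular $D$, the subspace $\ell\oplus(\g^h_1\cap\fn)$ is an $A$-stable Lagrangian in $\g^h_1$. By Lemma \ref{exchange}, the representation
$$J_X=J\bigl(\ell\oplus(\g^h_1\cap\fn)\oplus\g^h_{>1}\bigr)$$
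of $A$ does not depend on $D$, up to isomorphism. It has dimension $c$.

\begin{lemma}\label{jacquet}
For every regular $D$, there is an isomorphism of representations of $A$
$$J(\fr_M\oplus\fn)\cong J_X\otimes\delta_{\fn\cap\g^X}^{-1/2}.$$
\end{lemma}

\begin{proof}
The statement depends only on the chamber of $D$. So we may assume that $D$ is a cocharacter, which we identify with its derivative in $\g$. Following \cite{GGS1}, put $S_t=h+tD$ for rational $t\ge0$. Let $\fw_t^\pm$ be the sum of the spaces $\g(i,\alpha)$ with $i+t\alpha(D)=1$ and $\pm\alpha(D)>0$. Define isotropic subspaces
$$\fr_t^\pm=\ell\oplus\fw_t^\pm\oplus\g^{S_t}_{>1}.$$
Call $t$ critical if $\fw_t^+\oplus\fw_t^-\ne0$. There are finitely many critical values. If $t<t'$ and no critical value lies strictly between them, then $\fr_t^+=\fr_{t'}^-$. If $t$ is not critical, then $\fr_t^+=\fr_t^-$ is maximal isotropic in $\g^{S_t}_{\ge1}$. Theorem \ref{MW}, applied at nearby noncritical values, therefore gives
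\begin{equation}\label{dim}
\dim\pi_{\fr_t^+}=\dim\pi_{\fr_t^-}=c\qquad\text{for all }t>0.
\end{equation}
Moreover $J(\fr_0^+)=J_X$, and $\fr_t^+=\fr_M\oplus\fn$ for large $t$.

Let $t>0$ be critical. The two kernels of the pairing $\omega:\fw_t^+\times\fw_t^-\to F$ are $\fw_t^\pm\cap\g^X$. The eigenvalues of $h$ on $\fw_t^-$ exceed $1$, so $\fw_t^-\cap\g^X=0$. Put $\mathfrak z_t=\fw_t^+\cap\g^X$, choose an $A$-stable decomposition $\fw_t^+=\mathfrak x\oplus\mathfrak z_t$, and let $\fr'=\ell\oplus\mathfrak x\oplus\g^{S_t}_{>1}$. Lemma \ref{exchange} gives $J(\fr')\cong J(\fr_t^-)$. By \eqref{dim}, the natural equivariant surjection $\pi_{\fr'}\to\pi_{\fr_t^+}$ is then a bijection. As $\fr_t^+=\fr'\oplus\mathfrak z_t$, we obtain
$$J(\fr_t^+)\cong J(\fr_t^-)\otimes\delta_{\mathfrak z_t}^{-1/2}.$$
Finally, if $i\le0$ and $\alpha(D)>0$, the equation $i+t\alpha(D)=1$ has exactly one solution, and it is positive. Hence $\bigoplus_{t>0}\mathfrak z_t=\fn\cap\g^X$. Composing the isomorphisms at the critical values proves the lemma.
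\end{proof}

Now let $\chi$ be the real part of any weight of $A$ on $J_X$. The representation $J(\fr_M\oplus\fn)$ of $A$ is a quotient of $\pi_N\otimes\delta_\fn^{-1/2}$, because $\delta_{\fr_M}=1$. By Lemma \ref{jacquet}, $\pi$ has an exponent $\mu$ along $P_D$ with $\mu(D)=\chi(D)-\rho_{\g^X}(D)$. This proves Theorem \ref{exponents} for $p$-adic $F$.

\section{Losev's Decomposition}

In this section $F=\R$. After conjugation, we may assume that the Cartan involution $\theta$ satisfies $\theta X=-Y$ and $\theta H=-H$. Then $L$ is $\theta$-stable, and after a further conjugation in $L$ we may assume that $\theta=-1$ on $\fa=\operatorname{Lie}(A)$. In this section only, $\g=\fk\oplus\fp$ and $\fn$ denote the complexified Lie algebras, while $\fa$ remains real.

Schmid and Vilonen \cite{SV} proved that the Kostant--Sekiguchi correspondence carries the wave front cycle of $\pi$ to the associated cycle of its Harish-Chandra module $V$. Hence, for one choice of sign, the $K_\C$-orbit of
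$$\xi=\tfrac12(X+Y\pm iH)\in\fp$$
is open in the associated variety of $V$. The elements $\xi$ and $X$ are conjugate under the complex group generated by the triple, which commutes with $A$. So $\fa$ centralizes $\xi$, and $\rho_{\g^\xi}=\rho_{\g^X}$. Now put
$$\varphi(u)=\kappa(\xi,u),\qquad\omega(u,v)=\varphi([u,v]),$$
and fix an $\fa$-stable decomposition $\g=T\oplus\g^\xi$. The form $\omega$ is symplectic on $T$.

Let $U_\hbar\subset U(\g)[\hbar]$ be the subalgebra generated by $\hbar$ and the elements
$$u'=\hbar u-\varphi(u),\qquad u\in\g.$$
This is the Rees algebra of $U(\g)$, and
\begin{equation}\label{comm}
[u',v']=\hbar\,\omega(u,v)+\hbar\,[u,v]'.
\end{equation}
Give each $u'$ degree one and $\hbar$ degree two. Let $U^{(k)}$ be the span of all products of degree at least $k$. By \eqref{comm} and the Poincar\'e--Birkhoff--Witt theorem, the ordered monomials of degree at least $k$ form a basis of $U^{(k)}$. Let $R$ be the completion of $U_\hbar$, with its filtration $R^{(k)}$. Then $\hbar$ is not a zero divisor in $R$, and $R/\hbar R$ is the completed local ring of $\g^*$ at $\xi$. The bracket $\{a,b\}=\hbar^{-1}[a,b]$ maps $R^{(j)}\times R^{(k)}$ to $R^{(j+k-2)}$. We have $\g\subset R[\hbar^{-1}]$, the adjoint action of $\fa$ preserves each $R^{(k)}$, and $u\mapsto u'$ is $\fa$-equivariant.

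The following is a form of Losev's decomposition theorem \cite{L1}, \cite{L2}. We include a proof of the version that we use.

\begin{lemma}[Losev]\label{darboux}
There is an $\fa$-equivariant linear map $\iota:\g\to R$ such that $\iota(u)\in u'+R^{(2)}$ for all $u$, and
$$[\iota(u),\iota(v)]=\hbar\,\omega(u,v)\qquad\text{for }u\in T,\ v\in\g.$$
For every regular $D$, we have $\hbar\fn\subset\iota(\fn)R$.
\end{lemma}

\begin{proof}
By \eqref{comm}, symmetrization identifies $\operatorname{gr}R$ with $S(\g)[\hbar]$ in such a way that $\{u',\cdot\}$ becomes the derivation $\partial_u$ with $\partial_uv=\omega(u,v)$. For $u\in T$, these are exactly the constant vector fields in the variables from $T$. By the polynomial Poincar\'e lemma, the de Rham complex $\operatorname{Hom}(\bigwedge^\bullet T,\operatorname{gr}R)$ is exact in positive degrees. Primitives may be chosen equivariantly, since $\fa$ acts semisimply.

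We first construct $\iota$ on $T$. Suppose that
$$e(u,v)=\{\iota u,\iota v\}-\omega(u,v)$$
lies in $R^{(k)}$ for all $u,v\in T$, where $k\ge1$. This holds with $k=1$ for $\iota u=u'$. By the Jacobi identity, the image of $e$ in $\operatorname{gr}^kR$ is a closed $2$-form. So there is an equivariant $b:T\to R^{(k+1)}$ with
$$e(u,v)\equiv\{\iota u,bv\}+\{bu,\iota v\}\pmod{R^{(k+1)}}.$$
Since $\{bu,bv\}\in R^{(2k)}$, replacing $\iota$ by $\iota-b$ moves the error into $R^{(k+1)}$. These corrections converge.

For $z\in\g^\xi$, begin with $\iota z=z'$. If the $1$-form $u\mapsto\{\iota u,\iota z\}$ on $T$ has values in $R^{(k)}$, as it does initially with $k=1$, then its image in $\operatorname{gr}^kR$ is closed. This follows from the Jacobi identity, because $\{\iota u,\iota v\}$ is now a scalar. Subtracting from $\iota z$ a lift to $R^{(k+1)}$ of a primitive, chosen linearly and equivariantly in $z$, moves the error into $R^{(k+1)}$. In the limit we obtain $\iota$.

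For the last assertion, choose an ordered basis of $\g$ consisting of weight vectors, with those in $\fn$ first. Every element of $R$ is uniquely a convergent series of ordered monomials in $\hbar$ and the images of this basis under $\iota$. If $u\in\fn$ has weight $\alpha$, then $\hbar u=u'$, and only monomials of weight $\alpha$ occur in its expansion. Since $\alpha(D)>0$, each contains a factor from $\iota(\fn)$, and hence begins with one.
\end{proof}

Choose a good filtration $V_k$ of $V$, and put
$$V_\hbar=\bigoplus_k\hbar^kV_k,\qquad \widehat V=\varprojlim_k V_\hbar/U^{(k)}V_\hbar,\qquad \cV=\widehat V[\hbar^{-1}].$$
Completion is exact on finitely generated $U_\hbar$-modules. Indeed, the ring $\bigoplus_{k\in\mathbb Z}U^{(k)}s^k$ is generated over the central subring $\C[s^{-1},s^2\hbar]$ by the elements $su'$. By \eqref{comm}, their commutators have degree at most one in these generators. So this ring is Noetherian, and the Artin--Rees argument applies. Completing the sequence
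$$0\to V_\hbar\xrightarrow{\ \hbar\ }V_\hbar\to\operatorname{gr}V\to0,$$
we see that $\hbar$ is injective on $\widehat V$ and that $\widehat V/\hbar\widehat V$ is the completion of $\operatorname{gr}V$ at $\xi$. As $\xi$ lies in the support of $\operatorname{gr}V$, it follows that $\cV\ne0$. The inclusion $V\subset V_\hbar[\hbar^{-1}]$ gives a map of $\g$-modules $V\to\cV$.

\begin{lemma}\label{lagrangian}
The image $\overline{\fk}$ of $\fk$ in $\g/\g^\xi\cong T$ is Lagrangian. For every regular $D$, there is an $\fa$-stable Lagrangian $\Lambda\subset T$ which contains $T\cap\fn$ and is transverse to $\overline{\fk}$.
\end{lemma}

\begin{proof}
Since $\varphi$ vanishes on $\fk$, both $\fk$ and $\fp$ are isotropic. Their images span $T$, so both images are Lagrangian.

Write $T=T_+\oplus T_0\oplus T_-$ according to the sign of $\operatorname{ad}D$. Then $T_+=T\cap\fn$, the space $T_0$ is symplectic, and $\fa$ acts trivially on $T_0$. If $u\in T_+\cap\overline{\fk}$, then $[u,\xi]\in\fn\cap\fp$. This intersection is zero, because $\theta\fn$ is opposite to $\fn$. Hence $T_+\cap\overline{\fk}=0$. So $\overline{\fk}\cap(T_+\oplus T_0)$ projects injectively onto an isotropic subspace of $T_0$. Choose a Lagrangian $\ell\subset T_0$ meeting that subspace in zero, and take $\Lambda=T_+\oplus\ell$.
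\end{proof}

Fix a regular $D$ and such a $\Lambda$. Let $e_1,\dots,e_d$ be a basis of $\Lambda$ consisting of vectors of weights $\alpha_1,\dots,\alpha_d$. Complete it to a symplectic basis of $T$ by vectors $f_j$ of weights $-\alpha_j$, with $\omega(f_i,e_j)=\delta_{ij}$. Put $x_j=\iota(e_j)$ and $y_j=\iota(f_j)$. The $x_j$ commute, so $R$ contains the commutative ring
$$B=\C[[\hbar,x_1,\dots,x_d]],$$
and $[y_j,b]=\hbar\,\partial b/\partial x_j$ for $b\in B$. Define
$$E_D=\cV\Big/\sum_jx_j\cV,$$
a vector space over $\K=\C((\hbar))$.

\begin{lemma}\label{fiber}
(a) The space $E_D$ is finite dimensional over $\K$, and it is spanned by the image of $V$.\\
(b) Let $\cV'$ be a nonzero quotient of $\cV$ by a $B[\hbar^{-1}]$-submodule stable under the $y_j$. Then $\cV'\ne\sum_jx_j\cV'$. In particular, $E_D\ne0$.
\end{lemma}

\begin{proof}
Near $\xi$, the support of $\operatorname{gr}V$ is the smooth variety $K_\C\cdot\xi$. The differential at $\xi$ of $x_j$ modulo $\hbar$ takes the value $\pm\omega(u,e_j)$ on the tangent vector $[u,\xi]$. By Lemma \ref{lagrangian}, the $x_j$ therefore restrict to formal coordinates on $K_\C\cdot\xi$. Consequently $\widehat V/(\hbar,x_1,\dots,x_d)\widehat V$ is killed by a power of the maximal ideal of $R/\hbar R$. It is thus finite dimensional and spanned by the image of $V_\hbar$. The ring $B$ is complete, and $\widehat V$ is separated for its maximal ideal. By the complete form of Nakayama's lemma, $\widehat V$ is generated over $B$ by finitely many elements of $V_\hbar$. This proves (a).

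Suppose that $\cV'=\sum_jx_j\cV'$. Since $\cV'$ is finitely generated over $B[\hbar^{-1}]$, it is killed by an element congruent to $1$ modulo $(x_1,\dots,x_d)$. So its annihilator in $B$ is nonzero. This ideal is closed under division by $\hbar$, when the quotient lies in $B$. Taking commutators with the $y_j$ shows that it is also closed under each $\partial/\partial x_j$. Applying these operations to a nonzero element produces a unit. Hence $\cV'=0$.
\end{proof}

Next we separate the action of $\fa$ into an oscillator part and a remainder. For $C\in\fa$, define elements of $R[\hbar^{-1}]$ by
$$Q(C)=\frac1{2\hbar}\sum_j\alpha_j(C)(x_jy_j+y_jx_j),\qquad C^\flat=C-Q(C).$$
The element $\hbar Q(C)$ is the symmetrized image under $\iota$ of $\operatorname{ad}C|_T\in\mathfrak{sp}(T)\cong S^2T$. Thus $Q(C)$ and $C^\flat$ do not depend on $D$, on $\Lambda$, or on the basis. Both $C$ and $Q(C)$ have commutator $\alpha_j(C)x_j$ with $x_j$ and $-\alpha_j(C)y_j$ with $y_j$. So $C^\flat$ commutes with $B$ and with the $y_j$. Both $C$ and $C^\flat$ act on $E_D$, and the relation $y_jx_j=x_jy_j+\hbar$ gives
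\begin{equation}\label{shift}
C=C^\flat+\beta(C)\quad\text{on }E_D,\qquad\text{where }\beta=\tfrac12\sum_j\alpha_j.
\end{equation}
Note that $\beta(D)=\rho_T(D)=\rho_\g(D)-\rho_{\g^X}(D)$.

By \eqref{shift}, the operators $C^\flat$ commute on $E_D$. Let $\Sigma_D\subset\operatorname{Hom}_\R(\fa,\overline{\K})$ be the set of their joint eigenvalues over an algebraic closure of $\K$. It is finite and nonempty by Lemma \ref{fiber}.

\begin{lemma}\label{weights}
Every $\lambda\in\Sigma_D$ takes values in $\C$, and $\pi$ has an exponent $\mu$ along $P_D$ with $\mu(D)\le\operatorname{Re}\lambda(D)-\rho_{\g^X}(D)$. The set $\Sigma_D$ does not depend on $D$.
\end{lemma}

\begin{proof}
If $z\in\fn\cap\g^\xi$ has weight $\alpha$, then $\iota(z)$ commutes with the $x_j$. So it acts on $E_D$, where it raises generalized weights by $\alpha$. Starting from $\lambda$, subtract weights of $\fn$ one at a time for as long as it is possible to remain in $\Sigma_D$. Each step lowers the value at $D$ by a positive real number, so the process stops, at some $\lambda'\in\Sigma_D$. Then $\lambda'$ is still a joint eigenvalue of the $C^\flat$ on
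$$E'=E_D/\iota(\fn\cap\g^\xi)E_D.$$
Since $\fn=(T\cap\fn)\oplus(\fn\cap\g^\xi)$, the projection $\cV\to E'$ kills $\iota(\fn)\cV$. By Lemma \ref{darboux}, it kills $\fn\cV$. By Lemma \ref{fiber}(a), we obtain an $\fa$-equivariant surjection
$$(V/\fn V)\otimes_\C\K\to E'.$$
Now $V/\fn V$ is a Harish-Chandra module for $M$ \cite[\S2]{HS}, so it is a finite sum of generalized weight spaces for $\fa$. By \eqref{shift}, $\lambda'+\beta$ is one of its weights. Hence $\lambda'$ and $\lambda$ take values in $\C$. The corresponding exponent satisfies
$$\mu(D)=\operatorname{Re}\lambda'(D)+\beta(D)-\rho_\g(D)\le\operatorname{Re}\lambda(D)-\rho_{\g^X}(D).$$

For the last assertion, take any $\lambda\in\fa_\C^*$ and put
$$\cV_\lambda=\cV\Big/\sum_{C\in\fa}(C^\flat-\lambda(C))\cV.$$
Then $\lambda\in\Sigma_D$ if and only if $\cV_\lambda/\sum_jx_j\cV_\lambda\ne0$. By Lemma \ref{fiber}(b), this happens if and only if $\cV_\lambda\ne0$, a condition that does not involve $D$.
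\end{proof}

Taking $\chi=\operatorname{Re}\lambda$ for any $\lambda$ in this common set proves Theorem \ref{exponents} for $F=\R$.

\section{Proof of Theorem \ref{main}}

We need two standard bounds on exponents.

\begin{lemma}\label{standard}
Let $D\in\fa$ be regular, and let $\mu$ be an exponent of $\pi$ along $P_D$.\\
(a) We have $\mu(D)\ge\min_{w\in W}\langle w\nu_\pi,D\rangle$.\\
(b) Under the hypotheses of Corollary \ref{Lq}, $\mu(D)\ge-(1-2/q)\rho_\g(D)$.
\end{lemma}

\begin{proof}
Suppose $F$ is $p$-adic, and let $M'$ be the Levi subgroup carrying the tempered representation $\sigma$ in the Langlands data of $\pi$. By exactness of the Jacquet functor and the geometric lemma \cite{BZ}, we have
$$\mu(D)=\mu'(w^{-1}D)+\langle w\nu_\pi,D\rangle$$
for some $w\in W$ and some exponent $\mu'$ of $\sigma$ along $M'\cap w^{-1}P_Dw$. Casselman's criterion for temperedness gives $\mu'(w^{-1}D)\ge0$, which proves (a). His integrability criterion \cite[\S4.4]{C} gives $(q+\epsilon)(\mu(D)+\rho_\g(D))\ge2\rho_\g(D)$ for all $\epsilon>0$, which proves (b).

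Suppose $F=\R$. Choose a minimal parabolic $P_0$ with $A_0\subset P_0\subset P_D$ and nilradical $\fn_0$. A nonzero Harish-Chandra module for $M$ has nonzero coinvariants under $\fn_0\cap\operatorname{Lie}(M)$. So $\mu$ is the restriction of an exponent along $P_0$. Since $D$ is dominant, it suffices to treat those weights of $V/\fn_0V$ that are minimal for the order defined by sums of positive roots. These are the leading exponents of the $K$-finite matrix coefficients on the negative chamber \cite[\S6]{HS}. By Harish-Chandra's estimate for induced representations \cite[Chapter VII]{Kn}, each such coefficient is bounded at $\exp(-C)$, for dominant $C\in\fa_0$, by a polynomial in $C$ times
$$\exp\bigl(-\rho_\g(C)-\min_w\langle w\nu_\pi,C\rangle\bigr).$$
Parts (a) and (b) now follow from the criteria for growth and for integrability in terms of leading exponents \cite[\S7]{CM}.
\end{proof}

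Each weight space $\g_\alpha$ of $A$ is a module for the $\mathfrak{sl}_2$-triple, and $\dim(\g_\alpha\cap\g^X)$ is the number of its irreducible summands. The modules $\g_\alpha$ and $\g_{-\alpha}$ are dual. Therefore
\begin{equation}\label{even}
\rho_{\g^X}(-D)=\rho_{\g^X}(D),\qquad\text{and }\rho_{\g^X}(D)>0\text{ unless $D$ is central.}
\end{equation}

Let $\chi$ be as in Theorem \ref{exponents}, and let $D$ be regular. Applying that theorem and Lemma \ref{standard}(a) to $-D$ gives
$$-\max_w\langle w\nu_\pi,D\rangle\le-\chi(D)-\rho_{\g^X}(D).$$
This is the inequality of Theorem \ref{main}, and it extends to all $D\in\fa$ by continuity. If $\pi$ is Hermitian, uniqueness of Langlands data gives $-\nu_\pi\in W\nu_\pi$. Then $\max_w\langle w\nu_\pi,D\rangle$ is an even function of $D$, and averaging the inequalities for $D$ and $-D$ removes $\chi$. This proves Theorem \ref{main}.

If $\pi$ is tempered, we get $\rho_{\g^X}\le0$ on $\fa$. By \eqref{even}, $A$ is central in $G$. The identity component of the algebraic group $L/A$ is then reductive and anisotropic, so $L/Z(G)$ is compact. If $X$ lay in a proper Levi subalgebra, we could choose the triple there, and the split center of that Levi subgroup would be a noncentral split torus in $L$. This proves Corollary \ref{tempered}.

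Using Lemma \ref{standard}(b) in place of (a), and again averaging over $\pm D$, we get $\rho_{\g^X}\le(1-2/q)\rho_\g$ on $\fa$. Since $\rho_\g=\rho_{\g^X}+\rho_{\g/\g^X}$, this is Corollary \ref{Lq}.

\medskip
Finally, let $\widetilde G$ be a central extension of $G$ by a finite group of order $n$. If $F$ is $p$-adic, unipotent subgroups lift canonically, and Theorem \ref{MW} holds for $\widetilde G$ by \cite{P} and \cite{GGS2}. The proofs of Lemmas \ref{exchange} and \ref{jacquet} apply to the preimage $\widetilde A$ of $A$, since they do not use its commutativity. The $n$-th powers in $\widetilde A$ generate a subgroup of finite index that is central in $\widetilde M$, and we use this subgroup to define weights and exponents. The Langlands classification and Casselman's theory used in Lemma \ref{standard} carry over to $\widetilde G$; see \cite{BJ}.

If $F=\R$, then $\widetilde G$ is in Harish-Chandra's class. Linearity entered only through \cite{SV}. So our results hold for $\widetilde G$ if $\WF(\pi)$ is taken to be the set of real orbits that correspond, under Kostant--Sekiguchi, to the open $K_\C$-orbits in the associated variety.

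\section{Two Examples}

The examples below show that the bounds are attained. Write $\rho$ for the half sum of the positive roots of the split group $G$, and $\le$ for the dominance order. We use the standard fact that a unitary $\pi$ with dominant $\nu_\pi\le(1-2/q)\rho$ has matrix coefficients in $L^{q+\epsilon}(G/Z(G))$.

\begin{example}
Let $G=\mathrm{GL}_n(F)$, and let $X$ have Jordan blocks of sizes $\lambda_1\ge\dots\ge\lambda_r$. Let $m_1,m_2,\dots$ be the transposed partition. Let $\eta\in\R^n$ be the decreasing rearrangement of the union of the strings
$$\Bigl(\frac{m_c-1}2,\frac{m_c-3}2,\dots,\frac{1-m_c}2\Bigr).$$
The representation $\pi_\lambda$ unitarily induced from the trivial character of $\prod_c\mathrm{GL}_{m_c}(F)$ is irreducible and spherical. It has $\WF(\pi_\lambda)=\{G\cdot X\}$ and $\nu_{\pi_\lambda}=\eta$. We claim that Theorem \ref{main} forces $\nu_\pi\ge\eta$ for every Hermitian $\pi$ with $G\cdot X\in\WF(\pi)$, where $\nu_\pi$ is taken dominant. So it gives the best possible lower bound for every orbit.

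Let $\nu$ be dominant, with $-\nu\in W\nu$ and $\rho_{\g^X}(D)\le\max_w\langle w\nu,D\rangle$ on $\fa$. The torus $A$ consists of the matrices that are scalar on each Jordan block. For $I\subset\{1,\dots,r\}$, let $D$ be $1$ on the blocks in $I$ and $0$ on the others. Put $a_c=|I\cap\{1,\dots,m_c\}|$ and $k=\sum_{i\in I}\lambda_i=\sum_ca_c$. The inequality at $D$ says
$$\nu_1+\dots+\nu_k\ \ge\ \frac12\sum_{i\in I,\ j\notin I}\min(\lambda_i,\lambda_j)=\frac12\sum_ca_c(m_c-a_c).$$
Take $I=\{s,s+2,s+4,\dots\}\cap\{1,\dots,r\}$ with $s\ge1$. Then $a_c$ counts the entries of the $c$-th string that are at least $(s-1)/2$, and $a_c(m_c-a_c)/2$ is their sum. So the right side is $\eta_1+\dots+\eta_k$. By symmetry, the inequality between partial sums also holds at $n-k$. These indices include the endpoints and all the corners of the piecewise linear function $k\mapsto\eta_1+\dots+\eta_k$. The partial sums of $\nu$ are concave in $k$, so $\nu\ge\eta$, as claimed.

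The same argument applies to $\nu=(1-2/q)\rho$. It shows that $\pi_\lambda$ has matrix coefficients in $L^{q+\epsilon}$ for every $q$ permitted by Corollary \ref{Lq}.

The form $\chi$ cannot be dropped for arbitrary $\pi$, even when the central character is unitary. For $n=3$, take the spherical constituent of the representation induced from the character $|\det|^{1/6}\otimes|\cdot|^{-1/3}$ of $\mathrm{GL}_2\times\mathrm{GL}_1$. Its orbit has type $(2,1)$, and $\nu_\pi=(\frac23,-\frac13,-\frac13)$. At $D=(1,1,0)$ we have $\rho_{\g^X}(D)=\frac12$, whereas $\max_w\langle w\nu_\pi,D\rangle=\frac13$.
\end{example}

\begin{example}
Let $G$ be split of type $E_6$, $E_7$ or $E_8$, and let $X$ be a minimal nilpotent element. Let $\mathfrak l$ be the Lie algebra of $L$, and let $\g_1$ be the $1$-eigenspace of $\operatorname{ad}H$. On $\fa$ we have $\rho_\g=\rho_{\mathfrak l}+2\rho_{\g_1}$ and $\rho_{\g/\g^X}=\rho_{\g_1}$. So Corollary \ref{Lq} gives $q\ge4+2\rho_{\mathfrak l}(D)/\rho_{\g_1}(D)$ for nonzero $D\in\fa$. We evaluate this as follows.
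$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c|c|c}
G&\mathfrak l&\dim\g_1&D&\rho_{\mathfrak l}(D)&\rho_{\g_1}(D)&\text{bound}\\ \hline
E_6&\mathfrak{sl}_6&20&\frac13(2,2,-1,-1,-1,-1)&4&2&8\\
E_7&\mathfrak{so}_{12}&32&\frac12(1,1,1,1,1,\pm1)&15/2&3&9\\
E_8&\mathfrak e_7&56&\text{a coroot}&17&6&29/3
\end{array}$$
In the second row, the sign is chosen so that the eigenvalues of $D$ on the half-spin representation $\g_1$ are $0$ and $\pm1$.

For $p$-adic $F$, the minimal representation of $G$ is unitary and spherical, with $\nu_\pi=\rho-\varpi$, where $\varpi$ is the fundamental weight of the branch node \cite{KS}, \cite{GS}. Its matrix coefficients therefore lie in $L^{q+\epsilon}$ as soon as $2\rho\le q\varpi$. Comparing coefficients of the simple roots, the least such $q$ is $16/2$, $27/3$ and $58/6$ respectively. These are the three bounds in the table.
\end{example}

\end{document}
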